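\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ta}{\mathbf{t}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ol}{\overline}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Flow onto a solid wedge for arbitrary convex pressure laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A solid wedge is set into uniform motion in a gas at rest. For potential flow of a polytropic gas with $\gamma\geq1$, Elling and Liu, and later Bae, Chen and Feldman, constructed a self-similar solution with the weak oblique shock at the tip.

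We prove that a self-similar solution exists for every pressure law that is convex in the specific volume. The law need not be smooth or strictly convex, and its enthalpy may be bounded. Mach number and wedge angle are arbitrary, as long as a plane shock can bring the gas to the normal speed of the wedge face; one Mach number is excepted for laws with bounded acoustic impedance. The solution has the weak shock at the tip whenever the shock polar allows an attached shock, and a detached shock otherwise. The convexity assumption cannot be weakened.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

When a uniform supersonic stream meets a sharp wedge, the shock relations admit a weak and a strong straight shock through the tip if the wedge is thin, and no such shock if it is thick \cite{CoF}. Prandtl expected that only the weak shock occurs. Elling and Liu \cite{EL} turned this into an initial value problem: set the wedge in motion at time zero and see which shock forms. They constructed a self-similar potential flow with the weak shock at the tip, assuming supersonic flow behind that shock and a further geometric condition. Bae, Chen and Feldman \cite{BCF} removed both restrictions.

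These results are confined to polytropic gases with $\gamma\geq1$. Elling and Liu note that for $\gamma<1$ and for general pressure laws some of their steps need more work or fail. In one dimension, on the other hand, a piston pushed into a gas drives a single admissible shock as soon as the pressure is convex in the specific volume. We show that this assumption also suffices for the wedge.

\subsection{Main result}

We normalize density and sound speed of the undisturbed gas to $1$. A pressure law is given by its sound speed $c(\rho)=\sqrt{p'(\rho)}$ for $\rho\geq1$. We call it \emph{convex} if the impedance $\rho c(\rho)$ is nondecreasing, which says that $p$ is a convex function of $1/\rho$. At a jump, $c$ denotes the limit from the right. A convex law is \emph{regular} if $c$ is smooth and $(\rho c)'>0$. Put
$$h(\rho)=\int_1^\rho\frac{c(r)^2}{r}\,dr,\qquad q_*=\sqrt{2h(\infty)}\in(0,\infty].$$

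The wedge has half-angle $\tau$ and moves tip first along its axis with speed $M$. By symmetry we consider one side of the axis and treat the axis as a wall. We use the rest frame of the undisturbed gas, rotated so that the wedge face is horizontal. The velocity of the tip and the normal speed of the face are
$$b=M(-\cos\tau,\sin\tau),\qquad U=M\sin\tau .$$
In the coordinates $\xi=\vec x/t$ the gas fills the sector $\cU=\{b+se_1+s'b:s,s'>0\}$.

For a Lipschitz function $\psi$ on $\ol\cU$, define velocity, pseudo-velocity and density by
\begin{equation}\label{bern}
v=\nabla\psi,\qquad z=v-\xi,\qquad h(\rho)=\xi\cdot v-\psi-\tfrac12|v|^2 .
\end{equation}
We call $\psi$ a \emph{weak solution} if $\rho$ is well defined and bounded, $\psi=0$ for large $\xi_2$, and
\begin{equation}\label{weak}
\int_{\cU}\rho\,(z\cdot\nabla\vartheta-2\vartheta)\,d\xi=0\qquad\text{for all }\vartheta\in C_c^\infty(\R^2).
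\end{equation}
Then $\phi=t\psi(\vec x/t)$ is a Lipschitz weak solution of
$$\rho_t+\nabla\cdot(\rho\nabla\phi)=0,\qquad \phi_t+\tfrac12|\nabla\phi|^2+h(\rho)=0,$$
with the slip condition and with the gas at rest at $t=0$. This is the problem of \cite{EL} in another inertial frame.

For each velocity $v_C$ with $0<q_C:=|v_C|<q_*$, exactly one compressive plane shock accelerates the gas from rest to $v_C$ (Section \ref{s:shock}). Let $\sigma_C$ be its speed and $\rho_C,c_C,h_C$ the state behind it. This state has potential $\psi_C=v_C\cdot\xi-q_C\sigma_C$, and the shock is the line $\psi_C=0$. The \emph{$R$ shock} is the one with $v_R=(0,U)$. A plane shock is \emph{attached} if it passes through $b$ and $v_C\cdot e_2=U$. The \emph{weak shock} is the attached shock with the smallest $q_C$.

\begin{theorem}\label{main}
Let the pressure law be convex, $M>0$ and $\tau\in(0,\frac\pi2)$. Assume one of the following.
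\begin{itemize}
\item[(A)] An attached shock exists. Let $v_L$ be the velocity behind the weak shock.
\item[(D)] No attached shock exists, and $M<q_*$. Let $v_L=b$.
\end{itemize}
Put
\begin{align*}
\cR&=\{\xi\in\cU:\ \xi_1>0,\ \psi_R<0,\ |\xi-v_R|>c_R\},\\
\cL&=\{\xi\in\cU:\ \xi\cdot v_L^\perp>0,\ \psi_L<0,\ |\xi-v_L|>c_L\};
\end{align*}
the second set is empty unless the flow behind an attached weak shock is supersonic. Then there is a weak solution $\psi\leq0$ with the following properties.
\begin{enumerate}
\item The disturbed region $\cC=\{\xi\in\cU:\psi<0\}$ is convex. It is bounded above by a concave graph, the shock, whose tangents have distance between $1$ and $\sigma_L$ from the origin.
\item $\psi=\psi_L$ in $\cL$ and $\psi=\psi_R$ in $\cR$. The set $\Omega=\cC\setminus\ol{\cL\cup\cR}$ is bounded, and $|z|\leq c$ almost everywhere in it.
\item Almost everywhere $1\leq\rho\leq\rho_L$, and $v$ lies in the triangle with vertices $0,v_L,v_R$.
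\item In case (A) the shock starts at $b$. Seen from the wedge, density and velocity converge in $L^1_{\rm loc}$ to those of the steady weak shock as $t\to\infty$. In case (D) the shock meets the axis at a positive distance from $b$.
\item If the law is regular, then $\psi$ is smooth and $|z|<c$ in $\Omega$, up to the open wall and shock portions of $\partial\Omega$. The shock is smooth there and vanishes nowhere. The velocity is continuous on $\ol\cC$, except possibly at $b$ in case (A).
\end{enumerate}
\end{theorem}

\begin{remark}
By Proposition \ref{range}, (A) or (D) holds if and only if $M\sin\tau<q_*$, with the possible exception of $M=q_*$ when $\rho c$ is bounded. The restriction is necessary, because otherwise the $R$ shock does not exist. It is void if $h$ is unbounded. For $c^2=\rho^{\gamma-1}$ with $-1<\gamma<1$ the exact range is $(M\sin\tau)^2<2/(1-\gamma)$.
\end{remark}

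\begin{remark}
Suppose a $C^1$ pressure law is not convex. Then there are densities $\rho_I<\rho_R$ such that the impedance on $(\rho_I,\rho_R]$ is smaller than at $\rho_I$. Take $\rho_I$ as the undisturbed density. By \eqref{hug}, the plane shock to $\rho_R$ is slower than the sound ahead of it. It violates the Lax condition, and so does any flow that has it as $R$ shock. Hence the conclusion of Theorem \ref{main} holds for all undisturbed densities exactly when the law is convex.
\end{remark}

\begin{remark}
Only the restriction of the law to $[1,\rho_L]$ enters. So the theorem applies to van der Waals isentropes in their convex range, and to laws with kinks or with linearly degenerate pieces. We do not prove uniqueness. We also do not treat the composite waves that replace the shocks when the law is not convex.
\end{remark}

\subsection{Related work}

For polytropic laws with $\gamma\geq1$ and $\tau$ below the detachment angle, existence is due to \cite{EL,BCF}, and convexity of the shock to \cite{CFX}. In that setting \cite{BCF} also gives the optimal regularity at the sonic arcs, which we do not pursue. Its method goes back to the work of Chen and Feldman on regular reflection \cite{CFe}. For the Chaplygin gas ($\gamma=-1$) all shocks are characteristic and their position is known in advance; self-similar problems for it are solved in \cite{Se,CQ}. Lai and Sheng \cite{LS} construct supersonic flows of nonconvex gases at an expansive ramp. Elling \cite{E1} proved that the shock polar of potential flow has a unique critical point for convex laws; Lemma \ref{polar} is a version of his result.

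Several of our tools have predecessors. Shrinking the sonic circles, and the maximum principles for velocity and pseudo-Mach number, come from \cite{EL0,EL}. That the shock must be separated from the upstream sonic circle is the key point in \cite{BCF,CFe}. Level sets of the flow angle are used for steady bow shocks in \cite{E2}. Compactness of steady sonic-subsonic flows is proved in \cite{CDSW}.

\subsection{Overview}

Section \ref{s:pf} collects the shock relations, and Section \ref{s:max} proves maximum principles for an arbitrary regular law. In Section \ref{s:con} we solve approximate problems for regular laws by a degree argument, with bounds that survive the passage to a general convex law. The Appendix contains a linear result for domains with corners and a compactness lemma.

\subsection{Notation}

We write $x^\perp=(-x_2,x_1)$, $x\times y=x^\perp\cdot y$, and
$$\ta_\beta=(\cos\beta,\sin\beta),\qquad \nu_\beta=\ta_\beta^\perp .$$
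The Hessian is $\nabla^2$. On a boundary, $n$ is the outer unit normal and $\ta$ a unit tangent, and $\psi_{tt}=\ta\cdot\nabla^2\psi\,\ta$; similarly for $\psi_{nt}$, $\psi_{nn}$. We often regard $c$ and $\rho$ as functions of $h$.

\section{Potential flow}\label{s:pf}

\subsection{Self-similar potential flow}

Put $B=\frac12|\xi|^2-\psi$, so that $z=-\nabla B$ and $h=B-\frac12|z|^2$. For smooth solutions, \eqref{bern} and \eqref{weak} give
\begin{equation}\label{pde}
a:\nabla^2\psi=0,\qquad a=I-\frac{z\otimes z}{c^2},\qquad\nabla h=-\nabla^2\psi\,z .
\end{equation}
The function $K(h)=h+\frac12c^2$ is nondecreasing for a convex law, since $dK=(c/\rho)\,d(\rho c)$. For a regular law $G:=K'(h)>0$. The equation is elliptic where
$$D:=\tfrac12(c^2-|z|^2)=K(h)-B$$
is positive. In that case $a$ has eigenvalues $2D/c^2$ and $1$, so
\begin{equation}\label{saddle}
-\det\nabla^2\psi\geq \frac{D}{c^2}\,|\nabla^2\psi|^2 .
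\end{equation}

A \emph{wall} is a straight boundary with $z\cdot n=0$. There $\psi_{nt}=0$, and even reflection of $B$ continues the solution across the wall.

\subsection{Shock conditions}\label{s:shock}

Consider a shock with $\psi=0$ on its upstream side. Let $\nu$ be the normal pointing upstream, and write $\xi=\sigma\nu+T\ta$. Downstream we have
$$v=q\nu,\qquad z=-(w\nu+T\ta),\qquad w=\sigma-q .$$
Conservation of mass and \eqref{bern} give $\rho w=\sigma$ and $h=q\sigma-\frac12q^2$. For a compressive shock ($\sigma>0$, $\rho>1$) this is equivalent to
\begin{equation}\label{hug}
q^2=2h\,\frac{\rho-1}{\rho+1},\qquad
\sigma^2=\frac{2h}{1-\rho^{-2}}=\frac{\int_1^\rho(rc(r))^2r^{-3}dr}{\int_1^\rho r^{-3}dr}.
\end{equation}
Thus $q$ increases strictly from $0$ to $q_*$ with $\rho$. For a convex law $\sigma=\Sigma(q)$ is continuous and nondecreasing, and $\sigma\geq1$, $w\leq c$. The quotient $\Sigma(q)/q=\rho/(\rho-1)$ is decreasing. For a regular law $\sigma>1$ and $w<c$, and differentiation gives
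\begin{equation}\label{dsig}
\Sigma'(q)=\frac{\sigma(c^2-w^2)}{q(\sigma w+c^2)}>0,
\end{equation}
with a positive limit as $q\downarrow0$.

The shock conditions are therefore $\psi=0$ and
\begin{equation}\label{g}
g(\xi,v):=\Sigma(|v|)-\frac{\xi\cdot v}{|v|}=0 .
\end{equation}
For a regular law $g_v=\Sigma'\nu-(T/q)\ta$. Define the curvature $\kappa$ by $\partial_\ta\nu=\kappa\ta$, so that $\kappa\geq0$ if the downstream side is convex. Then $\partial_\ta\sigma=\kappa T$, and hence
\begin{equation}\label{curv}
\nabla^2\psi\,\ta=\kappa\Big(q\,\ta+\frac{T}{\Sigma'}\,\nu\Big).
\end{equation}

\subsection{Shock polar}

For a regular law we say that a point on a shock is of \emph{weak type} if
\begin{equation}\label{wt}
T^2>wq\Sigma'(q),\qquad\text{equivalently}\qquad g_v\cdot z>0 .
\end{equation}
By \eqref{dsig}, $wq\Sigma'<c^2-w^2$, so all points with $|z|\geq c$ are of weak type.

\begin{lemma}\label{polar}
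Fix $\xi$ and a unit vector $n$ with $0<N:=\xi\cdot n<|\xi|$. The shocks through $\xi$ with $z=-sn$, $s>0$, correspond to the zeros $s<N$ of
$$\Delta(s)=\rho s-N-\frac{|\xi|^2-N^2}{N-s},\qquad\text{where }h(\rho)=\tfrac12(|\xi|^2-s^2).$$
Let the law be regular. If $\Delta'(s_0)\leq0$, then $\Delta'(s)<0$ for all $s>s_0$. A zero is of weak type if and only if $\Delta'<0$ there. In particular, a zero of weak type is the largest zero.
\end{lemma}
\begin{proof}
Here $v=\xi-sn$, and \eqref{bern} with $\psi=0$ gives the value of $h$. A shock has $-z\cdot v=wq>0$, that is, $s<N$. Conservation of mass reads $(\rho z+\xi)\cdot v=0$, which is $\Delta(s)=0$.

We have $(\rho s)'=\rho\big(1-(\rho s)^2/(\rho c)^2\big)$. Since $K$ is increasing, the $s$ with $s<c$ form an initial interval. On it $\rho$ and $\rho c$ decrease and $\rho s$ increases, so $(\rho s)'$ decreases. Beyond it $(\rho s)'\leq0$. The last term of $\Delta$ has a negative, strictly decreasing derivative. This proves the claim about $s_0$.

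At a zero, $s^2=w^2+T^2$, $N-s=qw/s$ and $|\xi|^2-N^2=q^2T^2/s^2$. So
$$\Delta'=\frac\sigma w\Big(1-\frac{w^2+T^2}{c^2}\Big)-\frac{T^2}{w^2}.$$
By \eqref{dsig} this is negative exactly when \eqref{wt} holds.
\end{proof}

Attached shocks are the case $\xi=b$, $n=-e_1$, $N=M\cos\tau$. (If $v=(v_1,U)$ belongs to an attached shock, then $(b-v)\cdot v>0$, so $b_1<v_1<0$.) Since $\Delta\to-\infty$ as $s\uparrow N$, there is a largest zero whenever there is any. It gives the weak shock.

\begin{proposition}\label{range}
If (A) or (D) holds, then $U<q_*$. Conversely let $U<q_*$. Then (A) or (D) holds, unless $M=q_*$ and $\rho c$ is bounded.
\end{proposition}
\begin{proof}
The first claim follows from $U\leq q_L<q_*$. For the converse we may assume $M\geq q_*$. Then $\Delta$ is defined for $s_0<s<N$, where $s_0^2=M^2-q_*^2<N^2$, and $\rho\to\infty$ as $s\downarrow s_0$. If $s_0>0$, then $\rho s\to\infty$. If $s_0=0$, convexity gives $\frac12s^2=h(\infty)-h\geq\frac12c^2$, so $\rho s\geq\rho c\to\infty$. In both cases $\Delta$ changes sign.
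\end{proof}

Write $v_L=q_L\nu_{\lambda_*}$ with $0<\lambda_*<\frac\pi2$. The function
$$f(\beta)=\Sigma(U/\cos\beta)-b\cdot\nu_\beta$$
vanishes exactly at the angles of attached shocks, and $f(0)=\sigma_R-U>0$. Hence
\begin{equation}\label{f}
f>0\ \text{ on }[0,\lambda_*)\ \text{ in case (A)},\qquad f>0\ \text{ on }[0,\lambda_*]\ \text{ in case (D)}.
\end{equation}

\section{Maximum principles}\label{s:max}

In this section the law is regular and $\Omega$ is a bounded domain. We consider a solution $\psi\in C^1(\ol\Omega)$ with $|z|<c$ that is smooth up to the boundary, except at finitely many corners. The boundary consists of walls, shocks and arcs. An \emph{arc} is a piece of a circle $|\xi-v_C|=r<c_C$, with $\Omega$ on the inner side, on which $\psi$ equals the potential $\psi_C$ of a constant state. On an arc
\begin{equation}\label{arc}
v=v_C-\mu n,\qquad z=-(r+\mu)n,\qquad\psi_{tt}=-\mu/r
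\end{equation}
for some function $\mu$. We assume $\mu\geq0$.

\subsection{Functions of velocity and density}

\begin{lemma}\label{hopf}
Let $\Phi=\Phi(v,h)$ be smooth and not constant on $\Omega$, and put $k=\Phi_v-\Phi_hz$. Let $Z$ be the set where $\Phi$ attains its maximum over $\ol\Omega$, or over a component of a set $\{\Phi>\text{const}\}$. If $k\neq0$ on $Z$, then $Z\subset\partial\Omega$, and the following hold at points of $Z$ other than corners.
\begin{enumerate}
\item On a wall, $k$ is parallel to $n$.
\item On an arc, $k\cdot n\geq0$.
\item On a shock, $k\cdot n\neq0$. If $\kappa\geq0$ at the point, then $k\cdot n<0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\nabla\Phi=\nabla^2\psi\,k$. Differentiating \eqref{pde} shows that locally $a:\nabla^2\Phi=O(|\nabla^2\psi|)$. Where $k\neq0$, \eqref{saddle} gives $|\nabla^2\psi|=O(|\nabla\Phi|)$. So the strong maximum principle and the Hopf lemma apply to $\Phi$. The former gives $Z\subset\partial\Omega$. The latter gives $\nabla^2\psi\,k=\alpha n$ with $\alpha>0$. In particular $\nabla^2\psi$ is nonzero, hence indefinite, and $\ta\cdot\nabla^2\psi\,k=0$.

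On a wall this reads $(k\cdot\ta)\psi_{tt}=0$. As $\psi_{tt}=\psi_{nt}=0$ would force $\nabla^2\psi=0$, we get $k\cdot\ta=0$. On a shock, $k\cdot n=0$ would give $\psi_{tt}=0$, and then $\nabla^2\psi\,\ta=0$ by \eqref{curv}, a contradiction. Finally, if $k\cdot n\neq0$, the basis $k,\ta$ diagonalizes the indefinite form $\nabla^2\psi$, so $(k\cdot n)\psi_{tt}<0$. Now use \eqref{arc} and \eqref{curv}.
\end{proof}

\subsection{Pseudo-Mach number}

\begin{proposition}\label{ell}
Suppose that $h$ and $h_C$ lie in $[0,h_1]$, and that $\sigma\geq1+\delta_0$ on shocks. There is $\delta>0$, depending only on $h_1,\delta_0$ and the law, with the following properties.
\begin{enumerate}
\item Let $\|\omega\|_{C^2}\leq\delta$. Then $D-\omega$ has no local minimum with $D\leq\delta$ in $\Omega$, on a shock, or on a wall across which $\omega$ is even.
\item If $D$ has a local minimum on an arc, then $D\geq\delta(c_C-r)$ there.
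\end{enumerate}
\end{proposition}
\begin{proof}
We use $\nabla D=z-G\nabla^2\psi\,z$. Walls are reduced to interior points by reflection.

\emph{Interior.} Rotate so that $z=(|z|,0)$ at the minimum point; then $|z|=c+O(\delta)$. From $\nabla D=O(\delta)$ and \eqref{pde} we get
$$\psi_{11}=1/G+O(\delta),\qquad\psi_{12},\psi_{22}=O(\delta),\qquad a=\operatorname{diag}(O(\delta),1).$$
Moreover $\partial_1a=O(\delta)$, because $a_{11}=(2D+z_2^2)/c^2$, $z_2=0$ and $\partial_1z_2=\psi_{12}$. Therefore
$$a:\nabla^2h=|z|\,(\partial_1a):\nabla^2\psi-a:\big(\nabla^2\psi\,(\nabla^2\psi-I)\big)=O(\delta).$$
Also $\nabla h\cdot a\nabla h=O(\delta)$, and $a:\nabla^2B=\operatorname{tr}a=1+O(\delta)$. Thus $a:\nabla^2(D-\omega)=-1+O(\delta)$, which is impossible at a minimum.

\emph{Shock.} Here $T^2=c^2-w^2-2D$ is bounded below by a positive constant. By \eqref{curv}, the condition $\partial_\ta D=O(\delta)$ gives $G\kappa(q+w/\Sigma')=1+O(\delta)$. Then \eqref{dsig}, \eqref{curv} and \eqref{pde} determine the Hessian. Up to $O(\delta)$,
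$$G\,(\psi_{tt},\psi_{nt},\psi_{nn})=\frac{\big(\sigma T^2,\ T(\sigma w+c^2),\ w(\sigma w+2c^2)\big)}{c^2(\sigma+w)} .$$
Hence
$$\partial_nD=-w+G(w\psi_{nn}+T\psi_{nt})=\frac{c^2}{\sigma+w}+O(\delta).$$
A minimum of $D-\omega$ requires $\partial_nD\leq O(\delta)$, a contradiction.

\emph{Arc.} Here $0\geq\partial_nD=(r+\mu)(G\psi_{nn}-1)$, and \eqref{pde} gives $c^2\mu/r=2D\psi_{nn}$. So $\mu\leq CD$. On the other hand $h_C-h=O(\mu)$, so
$$D=K(h)-K(h_C)+\tfrac12(c_C^2-r^2)\geq\tfrac12(c_C^2-r^2)-C\mu .\qedhere$$
\end{proof}

\section{Construction of the flow}\label{s:con}

\subsection{Approach}

We replace the sonic arcs by slightly smaller arcs with Dirichlet data. If the flow behind the weak shock is subsonic, the left arc cuts off the tip. Rotating the $L$ state deforms this problem into one whose only solution is a plane shock. All solutions along the way obey a priori estimates, and a degree argument yields a solution.

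In Sections \ref{s:par}--\ref{s:deg} the law is regular with $h(\infty)=\infty$. In case (A) we assume that $b$ is a point of weak type on the $L$ shock. Section \ref{s:entire} removes these assumptions.

\subsection{Parameter set}\label{s:par}

Keep $q_L$ fixed and let $\lambda$ vary in $[0,\lambda_*]$. Put
$$v_L=q_L\nu_\lambda,\qquad U=q_L\cos\lambda,\qquad v_R=Ue_2,\qquad Y=\xi_2-U .$$
The wedge face lies on the line $Y=0$. In case (D) put $b=v_L$. Then $f>0$ on $[0,\lambda]$ for every $\lambda$. Indeed, if $\lambda-\beta=\theta$ is held fixed, then $b\cdot\nu_\beta=M\cos\theta$ does not change, whereas $U/\cos\beta=M/(\cos\theta+\tan\lambda\sin\theta)$ does not decrease as $\lambda$ decreases.

Take $r_R=c_R-\eta$ with a small constant $\eta>0$. Let $\xi_R$ be the point of the $R$ shock with $\xi_1>0$ at distance $r_R$ from $v_R$. It is of weak type for all $\lambda$. The right arc $P_R$ runs from the wall to $\xi_R$:
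$$\xi=v_R+r_Rn,\qquad n=(\cos\varphi,\sin\varphi),\qquad 0<\varphi<\varphi_R<\tfrac\pi2 .$$

In case (A), fix $r_L$ slightly below the value of $\min(c_L,|b-v_L|)$ at $\lambda=\lambda_*$. Put $\xi_L=\sigma_L\nu_\lambda-T_L\ta_\lambda$, where $T_L=(r_L^2-w_L^2)^{1/2}$. This point of the $L$ shock is of weak type. Its height $w_L\cos\lambda-T_L\sin\lambda$ above the wall is positive at $\lambda_*$, and hence for all $\lambda$. The left arc $P_L$ runs from the wall to $\xi_L$:
$$\xi=v_L+r_Ln,\qquad n=(-\cos\varphi,\sin\varphi),\qquad 0<\varphi<\varphi_L<\tfrac\pi2-\lambda .$$
Along both arcs, $\xi\cdot\nu_\beta$ increases with $\varphi$ for every $\beta\in[0,\lambda]$.

Constants below are independent of $\lambda$ and of the solution. They depend on the radii only where we say so.

\subsection{Function set}\label{s:fs}

We fix the free boundary by a partial hodograph transform. Put $x=\xi_1$ in case (A) and $x=\xi_1+\xi_2\tan\lambda$ in case (D), and let
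$$W=Y-\psi/U,\qquad\zeta=Y/W .$$
Then $\zeta=0$ on the wall and $\zeta=1$ on the shock. If $\psi=\psi_C$ on $P_C$, then $\zeta$ increases from $0$ to $1$ along $P_C$, with positive derivative. So $x=x_C(\zeta)$ and $W=W_C(\zeta)$ on $P_C$, with functions that are smooth in $(\zeta,\lambda)$. In case (D) put $x_L=0$, which is the axis. We have $x_L\leq0<x_R$; also $x_L$ is monotone and $x_R$ is unimodal. Hence the vertical sections of
$$Q=\{(x,\zeta):0<\zeta<1,\ x_L(\zeta)<x<x_R(\zeta)\}$$
are intervals.

The unknown is $W=u(x,\zeta)$, with $u\in W^{2,p}(Q)$ for some $p>2$ and $u=W_C$ on the sides that correspond to arcs. It determines $Y=\zeta u$ and $\psi=U(\zeta-1)u$. Let $\cO$ be the set of $(\lambda,u)$ such that on $\ol Q$
\begin{equation}\label{open}
u>0,\qquad(\zeta u)_\zeta>0,\qquad v_2>0,\qquad h>0,\qquad|z|<c .
\end{equation}
By the second condition, $(x,\zeta)\mapsto\xi$ is a $C^1$ diffeomorphism of $\ol Q$ onto a region $\ol\Omega$, and $\psi\in W^{2,p}(\Omega)$. The sides of $\Omega$ are a wall segment $A$, the arc $P_R$, a curve $S$, and a left side $\Gamma$. The latter is $P_L$ in case (A) and a segment of the axis in case (D). We have $\psi<0$ on $\ol\Omega\setminus\ol S$, and $S$ is a graph over $\xi_1$ with outer normal $\nu=v/|v|$.

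An \emph{approximate solution} is an element of $\cO$ that satisfies
\begin{equation}\label{approx}
\begin{gathered}
a:\nabla^2\psi=0\ \text{ in }\Omega,\qquad g(\xi,v)=0\ \text{ on }S,\qquad v_2=U\ \text{ on }A,\\
v\cdot\ta_\lambda=0\ \text{ on }\Gamma\ \text{ in case (D)}.
\end{gathered}
\end{equation}
In the variables $(x,\zeta)$ this is a quasilinear elliptic equation with oblique or Dirichlet conditions on a fixed domain (see Section \ref{s:deg}). We use the standard regularity theory for such problems \cite{GT,Li}: if the data are smooth, a $W^{2,p}$ solution is smooth up to smooth parts of the boundary, and its derivatives are bounded locally in terms of its $C^{1,\alpha}$ norm and the constants of ellipticity and obliqueness. By reflection in $A$, the solution is also smooth at the lower ends of the arcs.

In Sections \ref{s:vel}--\ref{s:reg}, $\psi$ is an approximate solution.

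\subsection{Velocity and shock normal control}\label{s:vel}

For $0\leq\beta\leq\lambda$ put $q_\beta=U/\cos\beta$ and $\ell_\beta=q_\beta(\xi\cdot\nu_\beta-\sigma_L)$. Note that $\ell_\lambda=\psi_L$.

\begin{proposition}\label{comp}
$\psi\geq\psi_R$ and $\psi\geq\ell_\beta$ in $\ol\Omega$.
\end{proposition}
\begin{proof}
We first check this on the arcs. On $P_R$,
$$\psi_R-\ell_\beta=U\xi_1\tan\beta+q_\beta\sigma_L-U\sigma_R\geq0 .$$
The functions $\psi_L-\ell_\beta$ and $\psi_L-\psi_R$ depend only on $\xi_1$ and are nonincreasing. So on $P_L$ it suffices to look at the rightmost point $\xi_L$, where $\psi_L=0$. There $\xi_L\cdot\nu_\beta\leq\sigma_L$, and $\xi_L\cdot e_2\leq U\sigma_L/q_L\leq\sigma_R$ because $\Sigma(q)/q$ decreases.

Each comparison function has the form $\ell=v_0\cdot\xi-|v_0|\sigma_0$ with $\sigma_0\geq\Sigma(|v_0|)$, $v_0\cdot e_2=U$ and $v_0\cdot\ta_\lambda\geq0$. After an arbitrarily small perturbation, $v_0\cdot e_2>U$ and $v_0\cdot\ta_\lambda>0$, while still $\sigma_0\geq\Sigma(|v_0|)$ and $\psi\geq\ell$ on the arcs.

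Suppose $\psi-\ell$ has a negative minimum. It is attained on $\partial\Omega$, away from the closed arcs. On $\ol A$ the function decreases in the direction $e_2$, and on the closed axis segment it decreases in the direction $\ta_\lambda$. These directions point into $\Omega$ or along its boundary. So the minimum is on $S$, and there $v_0-v$ is a nonnegative multiple of $\nu$. Thus $\nu=v_0/|v_0|$ and $q\leq|v_0|$. But then $\ell=|v_0|(\sigma-\sigma_0)\leq0=\psi$, a contradiction.
\end{proof}

It follows that \eqref{arc} holds with $\mu\geq0$. At $\xi_C$ both $v_C$ and $v_C-\mu n$ satisfy the shock conditions. As $\xi_C$ is of weak type, Lemma \ref{polar} gives
\begin{equation}\label{corner}
v(\xi_C)=v_C .
\end{equation}
Write $v=|v|\nu_\theta$ with $|\theta|<\frac\pi2$. The slope of $S$ is $\tan\theta$, and $\theta$ equals $\lambda$ at the left end of $S$ and $0$ at the right end.

\begin{proposition}\label{vel}
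$0\leq\theta\leq\lambda$ and $v_2\leq U$ in $\ol\Omega$; that is, $v$ lies in the triangle with vertices $0,v_L,v_R$. The shock $S$ is a concave graph, and $\sigma\leq\sigma_L$ on it. The minimum of $v_2$ is attained on $\ol A\cup\ol S$.
\end{proposition}
\begin{proof}
By \eqref{arc} and \eqref{approx}, $\theta\geq0$ on $\ol{P_R}$ and $\theta\leq\lambda$ on $\ol\Gamma$. At the lower end of an arc with $\mu>0$ we have $\psi_{12}=0$ and $\psi_{22}<0$. So $\psi_{11}>0$, and $\theta$ is strictly decreasing in $\xi_1$ along the wall there.

Let $\theta_0\geq0$, and consider a component of $\{\theta>\theta_0\}$. Apply Lemma \ref{hopf} to $\Phi=\theta$, for which $k=-\ta_\theta/|v|$. This vector is not normal to $A$, it is tangent to $S$, and $k\cdot n<0$ on $P_R$. The maximum is not at $\xi_R$, where $\theta=0$. It is not at the lower end of $P_R$, where $\theta>0$ means $\mu>0$. Hence the component meets $\ol\Gamma$.

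In the same way, for $\theta_0\leq\lambda$ every component of $\{\theta<\theta_0\}$ meets $\ol{P_R}$. Here one uses $\ta_\theta\cdot n=-\cos(\theta+\varphi)<0$ on $P_L$, and $\theta=\lambda$ on the axis. Taking $\theta_0=\lambda$ in the first statement and $\theta_0=0$ in the second gives $0\leq\theta\leq\lambda$.

Suppose $\xi',\xi''\in S$, with $\xi'$ to the left of $\xi''$, and $\theta(\xi')<\theta_0<\theta(\xi'')$. Join $\xi''$ to $\ol\Gamma$ within $\{\theta>\theta_0\}$, and $\xi'$ to $\ol{P_R}$ within $\{\theta<\theta_0\}$. The endpoints of the two paths alternate on $\partial\Omega$, so the paths meet, which is absurd. Hence $\theta$ is nonincreasing along $S$, and $S$ is concave.

At a point of $\ol S$ we have $0=\psi\geq\ell_\theta$, so $\sigma\leq\sigma_L$ and $q\leq q_L$. Thus $v_2\leq U$ at all corners, and also on $A$ and on the arcs. Lemma \ref{hopf} with $k=e_2$ excludes a larger maximum on $S$ or on the axis. With $k=-e_2$ it shows that a nonconstant $v_2$ has no minimum on the open arcs or on the axis.
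\end{proof}

Extend $S$ by its tangent rays at both ends, and call the resulting concave graph $\hat S$. Since $\xi\cdot\nu_\beta$ increases along the arcs, $\Omega$ lies below $\hat S$.

\subsection{Shock strength and density bounds}

\begin{proposition}\label{str}
There is $\delta>0$ such that $\sigma\geq1+\delta$ on $\ol S$, and $v_2\geq\delta$, $\delta\leq h\leq h_L$ in $\ol\Omega$.
\end{proposition}
\begin{proof}
For small $\epsilon$ and $U\leq r=|\xi|\leq1+\epsilon^4$ put
$$y=1+2\epsilon^4-r\in[\epsilon^4,1],\qquad V=\epsilon\,y^{2/3}e^{20y/U},\qquad\psi_\epsilon=-\int_{\epsilon^4}^yV\,dy ,$$
so that $\nabla\psi_\epsilon=V\xi/r$. For this potential, $h=rV-\psi_\epsilon-\frac12V^2$ lies between $\frac12U\epsilon^{11/3}$ and $O(\epsilon)$. We have $|\psi_\epsilon|\leq yV$, $1-r^2\geq y(2-y)-6\epsilon^4$ and $K'(0)>0$. Therefore
$$c^2-|z|^2=2\big(K(h)-K(0)\big)+1-r^2+2\psi_\epsilon\geq y\big(2-y-O(\epsilon)\big).$$
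Since $c=1+O(\epsilon)$,
\begin{equation}\label{barrier}
a:\nabla^2\psi_\epsilon\leq V\Big[\frac1r-\big(2-y-O(\epsilon)\big)\Big(\frac23+\frac{20y}U\Big)\Big]<0
\end{equation}
for $\epsilon\leq\epsilon_0$. To see the sign, use $r\geq\frac9{10}$ if $y\leq\frac1{10}$, and $r\geq U$ otherwise.

We claim that $\psi<\psi_\epsilon$ on $\ol\Omega\cap\{r\leq1+\epsilon^4\}$ for all $\epsilon\leq\epsilon_0$. This holds for very small $\epsilon$, because $\ol S$ lies outside the closed unit disc. At the first $\epsilon$ for which it fails, $\psi\leq\psi_\epsilon$ with equality at some point.

By \eqref{barrier} that point is not in $\Omega$ nor, after reflection, on the open axis segment. It is not on $\ol A$, where $\partial_2(\psi-\psi_\epsilon)=U-O(\epsilon)>0$. It is not on a closed arc, where $\psi\leq q_C(1+\epsilon^4-\sigma_C)<\psi_\epsilon$ if $\epsilon_0$ is small. So it lies on $\ol S$ and on the circle $r=1+\epsilon^4$, and the two curves are tangent. Then $\sigma=1+\epsilon^4$ and $q\geq V\geq\epsilon^{11/3}$. This contradicts $\sigma=\Sigma(q)$, because $\Sigma'(0+)>0$. The claim follows.

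Hence $\hat S$ avoids the disc $r<1+\epsilon_0^4$. The origin lies below $\hat S$, so by concavity the whole disc lies below every tangent. This bounds $\sigma$ and $q$ from below, and then $v_2$ by Proposition \ref{vel}.

Apply Lemma \ref{hopf} to $\pm h$, for which $k=\mp z$ is tangent to the walls. It shows that the extrema of $h$ are attained on $\ol S$, on the closed arcs, or at points with $z=0$; in case (D) the tip is such a point. On $\ol S$ the bounds for $h$ follow from those for $\sigma$. On $P_C$ we have $h\leq h_C$ by \eqref{arc}, and
$$K(h)>B=\tfrac12|\xi_C|^2\geq\tfrac12\sigma_R^2>K(0).$$
If $z=0$, then $\xi=v$ lies in the triangle and $\xi_2\geq U$, so $\xi=q_\beta\nu_\beta$ for some $\beta\in[0,\lambda]$. There $h=\frac12q_\beta^2-\psi\geq\frac12U^2$, and $\psi\geq\ell_\beta$ gives
$$h\leq q_\beta\sigma_L-\tfrac12q_\beta^2\leq q_L\sigma_L-\tfrac12q_L^2=h_L .\qedhere$$
\end{proof}

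In particular $c\geq1/\rho_L$, and $|\xi|\leq|v|+c$ is bounded.

\subsection{Tip control}

In case (A) take $\lambda=\lambda_*$ and $d=0$. In case (D) let $\lambda$ be arbitrary, and let $d$ be the height of the left end of $S$ above the wall. Put
$$s_L=\tan\lambda,\qquad\Lambda=1+s_L,\qquad X=\xi_1-b_1+\Lambda d .$$
On $\ol\Omega$ we have
\begin{equation}\label{cone}
X>0,\qquad X\geq d,\qquad 0\leq Y\leq d+s_LX\leq\Lambda X .
\end{equation}
In case (A) this follows from $Y\leq W$ and $0<W\leq s_LX$, the last inequality being $\psi\geq\psi_L$. In case (D) it holds because $\Omega$ lies to the right of the axis and below $\hat S$.

\begin{proposition}\label{tip}
In case (A), for every $\epsilon>0$ there is $X_1>0$ such that
$$0\leq\psi-\psi_L\leq\epsilon X\qquad\text{on }\ol\Omega\cap\{X\leq X_1\}.$$
In case (D), $d\geq d_0>0$. For $\lambda=\lambda_*$, the constants depend on the law only through $\rho_L$, a modulus of continuity of $\Sigma$, and positive lower bounds for $f$ on compact subsets of the interval in \eqref{f}.
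\end{proposition}
\begin{proof}
Choose $s_1$ close to $s_L$, smaller in case (A) and larger in case (D), such that
\begin{equation}\label{gap}
\Sigma(|v_0|)>\frac{b\cdot v_0}{|v_0|}\qquad\text{for }v_0=U(-s,1),\quad0\leq s\leq s_1 .
\end{equation}
This is possible by \eqref{f}. For small $\delta$ and $X_0$, with $\alpha=\delta^2$, put
$$W_0=s_1X\big(1-(X/X_0)^\alpha\big)-\delta\big(\Lambda^2X-Y^2/X\big),\qquad v_0=U(e_2-\nabla W_0).$$
On $\Omega_0=\ol\Omega\cap\{X\leq X_0\}$, the vector $v_0$ is within $O(\delta)$ of the segment in \eqref{gap}. We take $X_0$ so small that $\Omega_0$ misses $\ol{P_R}$; for $\lambda=\lambda_*$ it suffices that $X_0<M\cos\tau$. Define $X_1$ by $(X_1/X_0)^\alpha=\delta$. In case (D) we may assume $\Lambda d\leq X_1$, since otherwise we are done.

We claim that $W_0\leq W$ on $\Omega_0$. Suppose $W_0-W$ has a positive maximum, and note that $U\nabla(W_0-W)=v-v_0$. On $X=X_0$ we have $W_0\leq0$, and on $\ol{P_L}$ we have $W=s_LX\geq W_0$. On the closed axis segment $X\leq X_1$, so
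$$(v-v_0)\cdot\ta_\lambda=U(s_1-s_L)\cos\lambda+O(\delta)>0 .$$
So the maximum is at none of these places.

If it is on $S$, then $v-v_0$ is a nonnegative multiple of $\nu$. As $v_0\cdot e_2>0$, this gives $\nu=v_0/|v_0|$ and $|v_0|\leq q$. Hence $\xi\cdot v_0/|v_0|=\Sigma(q)\geq\Sigma(|v_0|)$. Since $|\xi-b|=O(X_0)$, this contradicts \eqref{gap}.

So the maximum is in $\Omega$ or on $A$; the latter is an interior point after reflection. There $v=v_0$, so $z_2=O(\delta+X_0)$. For $k=(-Y/X,1)$ we obtain, using $|z_1|<c$,
$$k\cdot ak\geq1+\frac{Y^2}{X^2}-\Big(\frac YX+O(\delta+X_0)\Big)^2\geq\frac12 .$$
The Hessian of $Y^2/X$ is $(2/X)k\otimes k$, so
$$a:\nabla^2W_0\geq\frac{\delta-s_1\alpha(1+\alpha)}X>0=a:\nabla^2W .$$
This is impossible at a maximum, and the claim is proved.

Thus $W\geq(s_1-O(\delta))X$ for $X\leq X_1$. In case (A) we conclude from $\psi-\psi_L=U(s_LX-W)$. In case (D) we evaluate at the point of $S$ with $X=X_1$, where $W=Y\leq d+s_LX_1$. This gives $d\geq\frac12(s_1-s_L)X_1$.
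\end{proof}

\subsection{Regularity and compactness}\label{s:reg}

\begin{proposition}\label{unif}
$D$ has a positive lower bound that depends on the radii. At distance at least $r$ from the arcs, it has a positive lower bound that depends on $r$ but not on the radii.
\end{proposition}
\begin{proof}
At $\xi_C$ we have $2D=c_C^2-r_C^2$ by \eqref{corner}. In case (D), $2D=c^2$ at $b$ and $2D=c^2-w^2$ at the left end of $S$. Proposition \ref{ell} with $\omega=0$ now gives the first claim; it applies at the lower ends of the arcs by reflection.

A point at distance $r$ from the arcs lies in the inner half of a disc, of radius comparable to $r$, that misses the arcs and is centered on every wall it meets. Let $\omega$ be a small multiple of a radial bump function on this disc. By Proposition \ref{ell}, $D-\omega$ has no negative minimum. So $D\geq\omega$.
\end{proof}

\begin{proposition}\label{cpt}
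Fix the radii. There is $\alpha>0$, independent of $p$, such that the approximate solutions are bounded in $C^{1,\alpha}(\ol Q)$ and satisfy \eqref{open} with a uniform margin. For $2<p<2/(1-\alpha)$ they form a compact subset of $\cO$.
\end{proposition}
\begin{proof}
\emph{The coordinate transform.} On $\ol S$ and on the arcs, $W$ is bounded below. For $S$ this follows because it rises from its left end, whose height is controlled by the choice of $\xi_L$ or by Proposition \ref{tip}. Let $\partial_Y$ denote the derivative at fixed $x$. Then $\partial_Y\psi\geq v_2\geq\delta$, where we may assume $\delta\leq U$. So $\delta Y-\psi$, which is comparable to $W$, does not increase upward along the lines $x=\text{const}$. These lines leave $\ol\Omega$ through $\ol S$ or an arc. Hence $W$ is bounded below in $\ol\Omega$. Moreover
$$\frac1{(\zeta u)_\zeta}=\partial_Y\zeta=\frac{Y\partial_Y\psi-\psi}{UW^2},\qquad v_1=-\frac{Uuu_x}{(\zeta u)_\zeta}.$$
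So $(\zeta u)_\zeta$ is bounded above and below and $\nabla u$ is bounded. With Propositions \ref{str} and \ref{unif} this gives the margin in \eqref{open}.

Map $Q$ to the unit square by a transformation affine in $x$, and regard $v$ as a function on the square. The Jacobian matrix of the map to $\ol\Omega$ and its inverse are bounded. By \eqref{saddle}, on any subdomain $V$,
\begin{equation}\label{area}
\int_V|\nabla v|^2\leq-C\int_V\det\nabla v=-\frac C2\oint_{\partial V}v\times dv .
\end{equation}
Corners do no harm here: since $\nabla v\in L^2$, they can be cut off along small circles whose images are arbitrarily short.

\emph{H\"older estimate.} We use Morrey's Dirichlet growth method. On each side, $v$ lies on a curve that depends smoothly on $\xi$:
\begin{center}
\begin{tabular}{lll}
side&curve&$v\times dv$\\ \hline
$A$&$se_1+Ue_2$&$-U\,ds$\\
axis&$s\nu_\lambda$&$0$\\
$P_C$&$v_C-\mu n$, \ $\mu\geq0$&$d(v_C\times v)\pm\mu^2d\varphi$\\
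$S$&$\Sigma^{-1}(\xi\cdot\nu_\theta)\,\nu_\theta$&$q^2d\theta$
\end{tabular}
\end{center}
Since $\theta$ is monotone on $S$, the total integral of $-\det\nabla v$ is bounded, even independently of the radii.

Let $V_r$ be the part of the square within distance $r$ of a boundary point. Assume that $r$ is small and that $\ol V_r$ contains no corner except possibly its center. Let $E(r)=\int_{V_r}|\nabla v|^2$, and let $l(r)$ be the length of the image under $v$ of the circular part of $\partial V_r$. Freeze $\xi$ at the center in the formulas of the table. On the straight parts of $\partial V_r$ this changes $v$ by $O(r)$. By the last column, and the monotonicity of $\theta$, it also changes $\int v\times dv$ by $O(r)$.

Each frozen curve is a bi-Lipschitz image of an interval. At the lower end of an arc, the two frozen curves lie on the same line $v_2=U$. At every other corner they meet only at the corner value of $v$, and they cross transversally. This is clear at the ends of the axis segment, and at $\xi_C$ it follows from Lemma \ref{polar} and \eqref{wt}. In all cases, the frozen pieces can therefore be traversed with total length at most $C(l+r)$. Adding two segments of length $O(r)$, we see that $\oint_{\partial V_r}v\times dv$ differs by $O(r)$ from the integral over a closed curve of length at most $C(l+r)$. So \eqref{area} and the Cauchy--Schwarz inequality give
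$$E(r)\leq Cl(r)^2+Cr\leq CrE'(r)+Cr .$$
Integration yields $E(r)\leq(r/R)^{2\alpha}(E(R)+CR)$ for $r<R$, with some small $\alpha>0$. The same holds for interior discs. Passing from interior discs to discs centered on a side, and then to discs centered at a corner, we get $E(r)\leq Cr^{2\alpha}$ for all centers. By Morrey's lemma \cite[Theorem 7.19]{GT}, $v$ is bounded in $C^\alpha$, and hence so is $\nabla u$.

\emph{Compactness.} Away from the corners all derivatives of $u$ are now bounded. At distance $r$ from a corner, subtract a tangent plane from $u$ and rescale by the factor $r^{-1-\alpha}$. The same local estimates give $|\nabla^2u|\leq Cr^{\alpha-1}$. So the solutions are precompact in $W^{2,p}$ for $p<2/(1-\alpha)$. Their limits lie in $\cO$ because of the margin in \eqref{open}.
\end{proof}

\subsection{Existence of approximate solutions}\label{s:deg}

We use the mod 2 degree of Smale \cite{Sm} in the following form. Let $\cX,\cY$ be separable Banach spaces, $\cO\subset[0,\lambda_*]\times\cX$ relatively open, and $F:\cO\to\cY$ smooth. Suppose that $F^{-1}(0)$ is compact and that $F_u$ is Fredholm of index $0$ at each zero. Suppose also that $F(0,\cdot)$ has exactly one zero, at which $F_u$ is invertible. Then $F(\lambda_*,\cdot)$ has a zero. (Near $F^{-1}(0)$, the preimage of a small regular value is a compact one-dimensional manifold with exactly one boundary point at $\lambda=0$. So it has another at $\lambda=\lambda_*$.)

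\begin{proposition}\label{exist}
There is an approximate solution for $\lambda=\lambda_*$.
\end{proposition}
\begin{proof}
Transport $u$ to the unit square and subtract a smooth extension of the Dirichlet data. Let $F$ be the tuple of residuals in \eqref{approx}, and let $\cX,\cY$ be the spaces of Section \ref{s:lin}. The Dirichlet data imply $v_2=U$ at the lower ends of the arcs, so $F$ maps into $\cY$. It is smooth because $p>2$. Its zero set is compact by Proposition \ref{cpt}.

Let $J$ be the Jacobian matrix of $(x,\zeta)\mapsto\xi$. A variation $\dot p$ of $\nabla u$, with $x,\zeta,u$ fixed, changes $v$ by
$$-\frac{Uu}{(\zeta u)_\zeta}\,J^{-T}\dot p .$$
Hence, up to nonvanishing factors, the principal part of $F_u$ is the pullback of $a:\nabla^2$ and of the outward vector fields $g_v$ on $S$, $-e_2$ on $A$ and $-\ta_\lambda$ on the axis. The remaining terms are compact operators.

We check the corner conditions of Section \ref{s:lin}, which are invariant under diffeomorphisms. At the lower end of an arc, $e_2$ is tangent to the arc. At $\xi_C$, the arc has normal $n=-z/|z|$, and $g_v\cdot n<0$ by \eqref{wt}. At both ends of the axis segment the two vector fields are normal to their sides. By Proposition \ref{cpt} the corner data range over a compact admissible set that does not depend on $p$. By Proposition \ref{fred} we can fix $p>2$ so that $F_u$ is Fredholm of index $0$ at every zero.

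Let $\lambda=0$. Then $\theta\equiv0$ by Proposition \ref{vel}, so $v_1=0$, and \eqref{pde} makes $\psi$ affine. Thus $\psi=\psi_R$ and $u\equiv w_R$, which is indeed an approximate solution. Regard an element $\dot u$ of the kernel of $F_u$ as a function of $\xi$. It changes $v$ by $-U\nabla\dot u$ and displaces the shock by $\dot ue_2$. So
$$a:\nabla^2\dot u=0\ \text{ in }\Omega,\qquad Ug_v\cdot\nabla\dot u+\dot u=0\ \text{ on }S,$$
with $\dot u=0$ on the arcs and $\partial_n\dot u=0$ on the walls. The walls can be removed by reflection. At a positive maximum on $\ol S$ we would have $g_v\cdot\nabla\dot u\geq0$, a contradiction. The same applies to $-\dot u$, so $\dot u=0$. Hence $F_u$ is invertible.
\end{proof}

\subsection{Construction of the entire flow}\label{s:entire}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Approximation of the law.} Increase $\rho c$ for $\rho>\rho_L+1$ so that $h(\infty)=\infty$, keeping the law convex, and regular if it was. This affects neither the case distinction nor the $L$ and $R$ states. If the law is regular, let $c_j=c$. Otherwise extend $m=\rho c$ by $1$ to $\rho<1$, and put
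$$\rho c_j(\rho)=\int m(\rho-s)\chi_j(s)\,ds+\frac{\rho-1}j,$$
with mollifiers $\chi_j$ supported in $(0,1/j)$. These laws are regular and have unbounded enthalpy. The functions $h_j$ and $\Sigma_j$ converge locally uniformly, and
\begin{equation}\label{usc}
\limsup c_j(\rho_j)\leq c(\rho)\qquad\text{whenever }\rho_j\to\rho .
\end{equation}

In case (D), the inequality \eqref{f} persists for large $j$, and we keep $M$ and $\tau$. In case (A), let $s^*=|b-v_L|$, the largest zero of $\Delta$. For fixed $s<N<M$, the quantity $\Delta(s)$ is strictly increasing in $N=M\cos\tau$. So we can choose $\tau_j\uparrow\tau$ so slowly that $\Delta_j(s^*)>0$, where $\Delta_j$ belongs to $c_j,M,\tau_j$. Then $\Delta_j$ has a largest zero $s_j>s^*$, and it is of weak type by Lemma \ref{polar}. The $s_j$ stay away from $N$, and each of their limits is a zero of $\Delta$. So $s_j\to s^*$, and the $L$ states converge.

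\emph{Extension.} For each $j$ take an approximate solution from Proposition \ref{exist}. The arcs divide the part of the sector below $\hat S$ into the domain $\Omega_j$ of this solution, a region to the right of $P_R$ and, in case (A), a region between $P_L$ and the tip. Extend the solution to these regions by $\psi_R$ and $\psi_L$, and by $0$ above $\hat S$. The resulting $\psi_j$ is continuous, and it obeys the bounds of item 3 for its own data. It satisfies the shock conditions and the slip condition. So the only error in \eqref{weak} is the jump of $\rho z\cdot n$ across the arcs.

On $P_C$ we have $h\leq h_C$ and $K(h)>h_C+\frac12r_C^2$. As $r_C\uparrow c_C$ this forces $h\to h_C$ and $\mu\to0$, so the jump tends to $0$. If instead $r_L\uparrow|b-v_L|<c_L$, then $P_L$ shrinks to a point. We choose the radii within $1/j$ of their upper bounds, and so close to them that the integral of the absolute value of the jump is at most $1/j$.

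\emph{The limit.} Along a subsequence the radii converge, and the $\psi_j$ and the concave graphs $\hat S$ converge locally uniformly. Let $\psi$ be the limit, and let $\cC$ be the part of $\cU$ below the limit graph. In the interior of the limit of the $\Omega_j$, Lemma \ref{minty} gives $\nabla\psi_j\to\nabla\psi$ almost everywhere, for a further subsequence, and $|z|\leq c$. Elsewhere the $\psi_j$ are locally affine, apart from a null set. So $\psi$ satisfies \eqref{weak}. By \eqref{usc}, the limit of $r_C$ is at most $c_C$. This proves items 1--3, except for the identity $\cC=\{\psi<0\}$.

Clearly $\psi\leq0$, and $\psi=0$ outside $\cC$. Suppose $\psi(\xi_0)=0$ with $\xi_0\in\cC$. Then $\xi_0\in\Omega$. Since $v$ lies in the triangle, $\psi$ vanishes on a cone with vertex $\xi_0$ that has the direction $e_2$ in its interior. If $|\xi_0|\geq1$, this contradicts $|z|\leq c$ in $\Omega$. So $|\xi_0|<1$. Near any zero of $\psi$ in the unit disc we have $B\leq\frac12-\delta$ for some $\delta>0$. The potentials $s\psi$, $0\leq s\leq1$, have $h\geq0$, and hence $D\geq\delta$ there. Subtracting the equation of the state of rest, we obtain for $-\psi\geq0$ a linear, uniformly elliptic equation in divergence form with bounded coefficients. By the Harnack inequality \cite[Theorem 8.20]{GT}, $\psi=0$ on all of $\cU\cap\{|\xi|<1\}$. This violates the slip condition near $(0,U)$.

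\emph{The tip.} The constants in Proposition \ref{tip} can be chosen independent of $j$, for large $j$. In case (D) this proves item 4. In case (A) the limit shock starts at $b$, and $0\leq\psi-\psi_L\leq o(\xi_1-b_1)$ in $\ol\cC$ as $\xi\to b$. At points above the shock, $\min(\psi_L,0)$ lies between $0$ and the value of $\psi_L$ at the shock point vertically below. Hence
$$t\psi(b+\vec x/t)\longrightarrow\min(v_L\cdot\vec x,0)\qquad(t\to\infty)$$
locally uniformly. The velocities therefore converge weakly, to $v_L$ below the weak shock and to $0$ above it. Both are extreme points of the triangle in which $v$ lies, so the convergence is strong in $L^1_{\rm loc}$. The density converges by \eqref{bern}. This proves item 4.

\emph{Regular laws.} Now the law is independent of $j$. The bounds of Proposition \ref{str} and the second bound of Proposition \ref{unif} are uniform in $j$. In case (A), Proposition \ref{tip} and concavity keep the shock away from the wall, except near $b$. Thus the local estimates in the proof of Proposition \ref{cpt} are uniform in $j$ away from the arcs and, in case (A), from $b$. This gives item 5, except for continuity at the sonic arcs.

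Let $\xi\in\Omega$ tend to a point $v_C+c_Cn$ of a closed sonic arc. Then $B\to K(h_C)$. Since $K(h)\geq B$ and $K$ is strictly increasing, $\liminf h\geq h_C$, and so $\limsup|z|\leq c_C$. All $v$ in the triangle satisfy $(v-v_C)\cdot n\leq0$. Hence
$$|z|^2=|v-v_C-c_Cn|^2+o(1)\geq|v-v_C|^2+c_C^2+o(1),$$
and $v\to v_C$.
\end{proof}

\section{Appendix}

\subsection{Linear problems in a square}\label{s:lin}

Let $Q$ be the unit square. Each side is either a Dirichlet side or carries a vector field $\gamma\in W^{1-1/p,p}$ with $\gamma\cdot n>0$. At least one side is a Dirichlet side. Let $a$ be a continuous positive definite matrix field on $\ol Q$. We call these data \emph{admissible} if each corner is of one of the following types.
\begin{enumerate}
\item[(i)] One side is Dirichlet, and the vector $\gamma$ of the other side is tangent to it.
\item[(ii)] One side is Dirichlet, with normal $n$, and the vector of the other side has $\gamma\cdot n<0$.
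\item[(iii)] Neither side is Dirichlet, and $\det(\gamma_i\cdot n_j)>0$.
\end{enumerate}
The type of each corner is fixed. Let $\cX$ consist of the $u\in W^{2,p}(Q)$ that vanish on the Dirichlet sides. Let $\cY$ be the product of $L^p(Q)$ and the spaces $W^{1-1/p,p}$ of the other sides, restricted to boundary data that vanish at the corners of type (i).

\begin{proposition}\label{fred}
If the corner values of $(a,\gamma)$ lie in a compact admissible set, there is $p_0>2$ such that
$$u\mapsto(a:\nabla^2u,\ \gamma\cdot\nabla u)$$
is a Fredholm operator of index $0$ from $\cX$ to $\cY$ for $2<p<p_0$.
\end{proposition}
\begin{proof}
We use two results from \cite{Gr}. First, a $W^{1-1/p,p}$ function on one side that vanishes at its endpoints is the normal derivative of a $W^{2,p}$ function whose other Cauchy data on $\partial Q$ all vanish \cite[Section 1.5.2]{Gr}. Second, consider a sector with a Dirichlet condition or a constant oblique condition on each side. If no nonzero harmonic function, homogeneous of degree $2-2/p$, satisfies both conditions, then
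$$\|u\|_{2,p}\leq C(\|\Delta u\|_p+\|u\|_{1,p})$$
for all $u\in W^{2,p}$ that satisfy them and are supported in the unit disc \cite[Section 4.3.2]{Gr}.

On a Dirichlet side let $\gamma$ denote the tangent. At corners of types (ii) and (iii) the two vectors $\gamma$ are independent, so arbitrary corner values of the boundary data can be removed by subtracting a smooth element of $\cX$. By the first result, the boundary operator then has a bounded right inverse.

Freeze the coefficients at a corner and make $a=I$ by a linear map. If the resulting sector has angle $\omega$, the excluded degrees $s$ are given by
$$(s-1)\omega\equiv\arg\gamma_1-\arg\gamma_2\pmod\pi .$$
At a given corner, $\gamma_1$ and $\gamma_2$ are either always or never parallel. So on a compact set of data no degree lies in some interval $(1,1+\delta)$, and the second result applies for $p$ close to $2$. The usual freezing argument, with the $L^p$ estimates away from the corners, now gives
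$$\|u\|_{2,p}\leq C\big(\|(a:\nabla^2u,\gamma\cdot\nabla u)\|_{\cY}+\|u\|_{C^1}\big).$$
Hence the operator is semi-Fredholm, and its index is constant along continuous paths of admissible data whose corner values stay in a fixed compact admissible set.

Normalize $\gamma\cdot n=1$. Let $a^0$ be a smooth positive definite field with unit diagonal that is constant near each corner. Choose it with $n_1\cdot a^0n_2=-1/\sqrt2$ at corners of type (ii), and $n_1\cdot a^0n_2=0$ at the others. Put $\gamma^0=a^0n$. The segment from $(a,\gamma)$ to $(a^0,\gamma^0)$ consists of admissible data, and we choose $p_0$ for all such segments.

The equation $\nabla\cdot(a^0\nabla u)=f$ with zero Dirichlet and conormal data has a unique $H^1$ solution. Near a corner, a linear map turns this into a problem for the Laplacian with Dirichlet and Neumann conditions in an angle $\pi/4$ or $\pi/2$. Odd and even reflections show that $u\in W^{2,p}$ if $f\in L^p$. So this problem defines an isomorphism of $\cX$ onto $\cY$. It differs from the operator for $(a^0,\gamma^0)$ by a compact term, so the index is $0$.
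\end{proof}

\subsection{Compactness of subsonic flows}

The next lemma is a monotonicity argument of Minty type. It needs neither uniform ellipticity nor strict convexity.

\begin{lemma}\label{minty}
Let $c_j$ converge to a convex law with $h(\infty)=\infty$ as in Section \ref{s:entire}. Let $\psi_j$ be uniformly Lipschitz solutions for $c_j$ on a bounded open set, with $h_j\geq0$ and $|z_j|\leq c_j$. If $\psi_j\to\psi$ uniformly, then a subsequence of $\nabla\psi_j$ converges to $\nabla\psi$ almost everywhere, and the limit satisfies $h\geq0$ and $|z|\leq c$.
\end{lemma}
\begin{proof}
For a number $B\geq0$, let $Z(B)$ be the set of vectors $z$ for which $h=B-\frac12|z|^2$ satisfies $h\geq0$ and $K(h)\geq B$. Since $K$ is nondecreasing and right continuous, $Z(B)$ is a closed disc centered at $0$. By \eqref{usc}, all cluster points of $z_j(\xi)$ lie in $Z(B(\xi))$ for almost every $\xi$. By convexity, so does the weak limit $z(\xi)$.

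On $Z(B)$ put $J(z)=\rho z$, where $\rho=\rho(B-\frac12|z|^2)$. The function $s\mapsto\rho s$ of $s=|z|$ is Lipschitz, with derivative $2\rho(K(h)-B)/c^2\geq0$. Therefore
$$(J(z')-J(z))\cdot(z'-z)\geq0\qquad\text{on }Z(B).$$
Equality with $z'\neq z$ is possible only if $z\neq0$ and $K$ is equal to $B$ on an interval. There are at most countably many such values of $B$, and $z=-\nabla B$ vanishes almost everywhere on their preimage. So for almost every $\xi$, equality with $z=z(\xi)$ implies $z'=z(\xi)$.

Test the equation for $\psi_j$ with $\vartheta(\psi_j-\psi)$, where $\vartheta\geq0$ is a cutoff function. Using weak convergence we get
$$\int\vartheta\,\big(\rho_jz_j-J(z)\big)\cdot(z_j-z)\,d\xi\longrightarrow0 .$$
The integrand is bounded, and its negative part tends to $0$ almost everywhere. So it tends to $0$ in $L^1$, and almost everywhere along a subsequence. Then $z(\xi)$ is the only cluster point of $z_j(\xi)$.
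\end{proof}

\end{document}
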